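\documentclass[11pt, letterpaper, oneside]{amsart}

\usepackage{amsmath, amssymb, amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Ham}{\operatorname{Ham}}
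\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Observables and a Stone--Weierstrass theorem]{$L_\infty$-algebras of observables and a Stone--Weierstrass theorem for flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the higher Dirac structures on a compact manifold whose observables can move any pair of points to any other pair. They are the graphs of the zero form, of volume forms and of powers of symplectic forms. For symplectic and volume forms we characterize the sets of observables that generate all the others, and we show that two generic observables suffice.

These results follow from a global version of Cartan's classification of infinite Lie groups. Suppose that the flows of an arbitrary family of smooth vector fields act 2-transitively on a compact manifold. Unless they lie in a finite-dimensional Lie group or preserve a contact structure, their products approximate in the $C^\infty$ topology either all diffeomorphisms isotopic to the identity, or all Hamiltonian diffeomorphisms of an invariant, possibly twisted, symplectic or volume form.
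\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{intro}

The observables of a classical mechanical system are the functions on a symplectic manifold $M$, and each of them generates a flow. There are many observables: their flows act transitively on configurations of any finite number of points \cite{Boothby}. They are also easy to generate as an associative algebra. By Nachbin's smooth version of the Stone--Weierstrass theorem \cite{Nachbin}, a unital subalgebra of $C^\infty(M)$ is dense as soon as it separates points and tangent vectors.\\

In field theory the symplectic form gives way to a closed form of higher degree, or more generally to an involutive isotropic subbundle of $E^p=TM\oplus\wedge^pT^*M$. Rogers \cite{Rogers} and Zambon \cite{Zambon} showed that the observables of such a structure form a Lie $p$-algebra. Neither of the above facts carries over. A differential form is an observable only if it solves a system of equations, which is usually overdetermined, and multiple transitivity often fails \cite{RW}. Moreover the Lie $p$-algebra comes without an associative product, so new observables have to be obtained from brackets and flows. Two questions arise. Which structures have enough observables? And when does a set of observables generate all the others?

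We answer both on compact manifolds, taking ``enough'' to mean that the flows act transitively on pairs of distinct points.\\

The first part of the paper (\S\ref{two}--\S\ref{proof}) deals with arbitrary families of vector fields. This is the case of the subbundle $TM\subset E^p$, and it contains all the other cases. The main results are
\begin{itemize}
\item Thm. \ref{main}: if the flows of a family of vector fields act 2-transitively, then the closed Lie algebra they generate is finite-dimensional, or preserves a contact structure, or consists of all vector fields, or contains with finite codimension the Hamiltonian vector fields of a twisted symplectic or volume form.
\item Thm. \ref{proj}: in the last two cases, the orthogonal projection onto \emph{any} closed invariant space of vector fields is a pseudodifferential operator. This is the key step in the proof of Thm. \ref{main}.
\end{itemize}

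The list in Thm. \ref{main} comes from Cartan's classification of primitive infinite Lie algebras \cite{Cartan,Guillemin,Shnider,MT}, which we use. That classification concerns Taylor series at one point. It describes a Lie algebra of smooth vector fields only if the latter is known to be defined by differential equations. Thm. \ref{main} says that, contact structures aside, 2-transitivity forces this up to a finite-dimensional ambiguity.

The approximation theorems known to us start from more structure. Gromov's maximality theorem \cite[\S 3.4.4]{Gromov} concerns groups which already contain the symplectomorphisms. Agrachev and Caponigro \cite{AC} allow multiplication of the vector fields by arbitrary functions, and Berger and Turaev \cite{BT} treat an explicit family of Hamiltonians. Agrachev and Sarychev \cite{AS} control finite sets of points with two generic vector fields, and they approximate diffeomorphisms under the hypothesis that the Lie algebra approximates arbitrary vector fields. For homeomorphisms of the circle, a classification in the spirit of Thm. \ref{main} is due to Giblin and Markovic \cite{GM}.\\

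The second part of the paper (\S\ref{obs}) returns to observables. Our main results there are:
\begin{itemize}
\item Thm. \ref{enough}: an involutive isotropic subbundle of $E^p$ has enough observables if and only if it is the graph of the zero form, of a volume form, or (locally and up to sign) of a power of a symplectic form. This is a converse to Boothby's theorem.
\item Thm. \ref{SW}: a set of functions on a symplectic manifold generates all observables if and only if its flows act 2-transitively. The same holds for volume forms, provided that the flows preserve no symplectic form up to sign.
\item Thm. \ref{generic}: the flows of two generic observables generate a dense subgroup of the Hamiltonian group, and those of two generic vector fields generate a dense subgroup of $\Diff_0(M)$.
\end{itemize}
We do not prove a density theorem for contact vector fields. That case plays no role for observables, and it is among the open questions of \S\ref{open}.

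\section{Review: observables and flows}\label{review}

In this section we recall the notions we need and fix the notation. Throughout, $M$ is a compact connected manifold without boundary, of dimension $n\ge2$. Spaces of sections and of diffeomorphisms carry the $C^\infty$ topology. We write $\fX(M)$ for the vector fields and $\Diff_0(M)$ for the identity component of the diffeomorphism group.

\subsection{Observables}

Let $p\ge1$. The bundle $E^p$ has the pairing $\iota_X\beta+\iota_Y\alpha$ and the Dorfman bracket $[X,Y]+\cL_X\beta-\iota_Yd\alpha$, where $X+\alpha$ and $Y+\beta$ are sections. Let $L\subset E^p$ be an isotropic subbundle whose sections are closed under the bracket. It is a \emph{higher Dirac structure} if it equals its orthogonal.

A form $\alpha\in\Omega^{p-1}(M)$ is an \emph{observable} if $X_\alpha+d\alpha\in\Gamma(L)$ for some vector field $X_\alpha$, called a \emph{Hamiltonian vector field}. The observables are the degree zero part of a Lie $p$-algebra \cite[Thm. 6.7]{Zambon}. Its binary bracket is $\{\alpha,\beta\}=\iota_{X_\alpha}d\beta$, with Hamiltonian vector field $[X_\alpha,X_\beta]$. The subbundles $L$ which project isomorphically onto $TM$ are the graphs $\{X-\iota_X\omega\}$ of closed $(p+1)$-forms \cite[Prop. 3.2]{Zambon}. For these the defining equation reads $d\alpha=-\iota_{X_\alpha}\omega$.

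We need to allow coefficients in a flat real line bundle $\Lambda$. The operators $d$ and $\cL_X$ on $\Lambda$-valued forms are defined using local parallel frames.

\begin{defi}
A \emph{classical form} is a closed form $\Theta\in\Omega^{p+1}(M,\Lambda)$ which is either nowhere zero and of degree $n$, or non-degenerate and of degree $2$. We attach to it the Lie algebras
\begin{align*}
\fh(\Theta)&:=\{X:\iota_X\Theta\text{ is exact}\},\\
\fs(\Theta)&:=\{X:\cL_X\Theta=0\},\\
\fc(\Theta)&:=\{X:\cL_X\Theta=c\,\Theta\text{ for some }c\in\RR\}.
\end{align*}
\end{defi}

Every $\alpha\in\Omega^{p-1}(M,\Lambda)$ determines a unique $X_\alpha$ with $d\alpha=-\iota_{X_\alpha}\Theta$, and these vector fields make up $\fh(\Theta)$. The three Lie algebras are closed in $\fX(M)$, and the inclusions $\fh(\Theta)\subset\fs(\Theta)\subset\fc(\Theta)$ have finite codimension. We denote by $\Ham(M,\Theta)$ the group of time-one maps of time-dependent vector fields in $\fh(\Theta)$.

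\subsection{Flows}

\begin{defi}\label{gen}
Let $\cV\subset\fX(M)$ be any subset. We denote by $G$ the group generated by the flows of the elements of $\cV$, and by $\overline G$ its closure in $\Diff(M)$. The \emph{Lie algebra of $\cV$} is
$$\g:=\text{the closed linear span of }\{g_*X: g\in G,\ X\in\cV\}.$$
We say that $\cV$ is \emph{2-transitive} if $G$ acts transitively on ordered pairs of distinct points of $M$.
\end{defi}

We use Sussmann's orbit theorem \cite{Sussmann} in the following form. Let $N$ be the manifold of points, of pairs of distinct points, of covectors or of tangent subspaces of $M$. The $G$-orbits in $N$ are immersed submanifolds, and the tangent space of an orbit consists of the values of the vector fields induced on $N$ by $\g$.

\begin{lemma}\label{basic}
\begin{itemize}
\item[a)] The flows of all, possibly time-dependent, vector fields in $\g$ lie in $\overline G$. Hence they preserve every closed $G$-invariant subspace of $\fX(M)$. In particular $\g$ is a Lie algebra.
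\item[b)] $\cV$ is 2-transitive if and only if the evaluation $\g\to T_xM\oplus T_yM$ is onto for all $x\ne y$.
\item[c)] If $M$ and $\cV$ are real analytic, then $\g$ is the closure of the Lie algebra generated by $\cV$.
\end{itemize}
\end{lemma}

\begin{proof}
a) The vector fields whose flow lies in $\overline G$ form a closed set, which contains the $g_*X$ and is stable under scalars. It is stable under sums by Trotter's product formula. This formula holds in the $C^\infty$ topology, as one sees by applying it to the prolongations to jet bundles. For the same reason a time-dependent flow is a $C^\infty$ limit of products of autonomous flows.

b) This follows from the orbit theorem, since the manifold of pairs of distinct points is connected.

c) Let $\mathfrak l\subset\g$ be the Lie algebra generated by $\cV$, and let $u$ be a continuous functional vanishing on $\mathfrak l$. For $X\in\cV$ and $Y\in\mathfrak l$, the function $t\mapsto u((e^{tX})^*Y)$ is analytic and all its derivatives vanish at $0$. So it is zero. By the Hahn--Banach theorem the closure of $\mathfrak l$ is $G$-invariant.
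\end{proof}

Suppose that $G$ is transitive. Then every $\overline G$-invariant geometric object on $M$ is smooth, because it is obtained locally from its value at one point by composing $n$ flows. If $E\subset\fX(M)$ is a $G$-invariant subspace, the $k$-jets of its elements form a subbundle $J^kE\subset J^kTM$. So $E$ is annihilated by the differential operator
\begin{equation}\label{Dk}
D^k_E\colon Y\mapsto j^kY \bmod J^kE .
\end{equation}
Fix $x\in M$ and write $V:=T_xM$. We denote by $E_0\subset\mathfrak{gl}(V)$ the space of linear parts of the elements of $E$ that vanish at $x$. The principal symbol of $D^1_E$ at $\xi\in V^*$ is $v\mapsto v\otimes\xi \bmod E_0$. Finally, $\hat\g$ denotes the closure, in the formal vector fields, of the Taylor series at $x$ of the elements of $\g$.

\section{Two-transitive families of vector fields}\label{two}

In this section we state the main theorem and carry out the geometric part of its proof.

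\begin{thm}\label{main}
Let $\cV$ be a 2-transitive set of vector fields on $M$, with Lie algebra $\g$. Then one of the following holds:
\begin{itemize}
\item[a)] $\g$ is finite-dimensional;
\item[b)] $\g$ preserves a contact structure, and $\hat\g$ is the Lie algebra of formal contact vector fields;
\item[c)] $\g=\fX(M)$, and $G$ is dense in $\Diff_0(M)$;
\item[d)] there is a classical form $\Theta$ such that $\fh(\Theta)\subset\g\subset\fc(\Theta)$, and $\overline G$ contains $\Ham(M,\Theta)$.
\end{itemize}
\end{thm}

The proof is completed in \S\ref{proof}.

\begin{remark}\label{Tits}
Case a) is known. The flows of $\g$ then generate a connected Lie group acting 2-transitively on a compact manifold. By a theorem of Tits \cite{Tits} (see \cite{Kramer}), the group is simple and non-compact, the stabilizer of a point is parabolic, and $M$ is a sphere or a projective space. In particular $\g_0$ contains an element all of whose eigenvalues are positive, namely a grading element of the parabolic subalgebra.
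\end{remark}

\begin{ex}
The line bundle in d) is needed, as the area-preserving vector fields on $\RR P^2$ show. Transitivity on points would not suffice: consider the lifts to the sphere of the vector fields on $\RR P^n$.
\end{ex}

\subsection{The formal type}

We recall Cartan's theorem \cite{Cartan}; complete proofs are in \cite{Guillemin,Shnider,MT}. Let $\mathfrak l$ be an infinite-dimensional closed Lie algebra of formal vector fields on $\RR^n$. Assume that its values at the origin span $\RR^n$, and that the elements vanishing at the origin form a maximal subalgebra. Then, in suitable formal coordinates, either $\mathfrak l$ consists of holomorphic vector fields on $\RR^n=\CC^{n/2}$, or $\mathfrak l$ is the Lie algebra of
\begin{itemize}
\item[(W)] all formal vector fields;
\item[(S)] those preserving the standard volume form, either exactly or up to a constant factor;
\item[(H)] those preserving the standard symplectic form, either exactly or up to a constant factor, where $n\ge4$;
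\item[(K)] those preserving the standard contact structure.
\end{itemize}

\begin{prop}\label{formal}
Let $\cV$ be 2-transitive and $\g$ infinite-dimensional. Then $\hat\g$ is of type \emph{(W)}, \emph{(S)}, \emph{(H)} or \emph{(K)}. In the last case $\g$ preserves a contact structure on $M$.
\end{prop}

\begin{proof}
We start with a formula. Let $C$ be a distribution near $x$ which is preserved by $\g$. Take $X,Y\in\g$ with values in $C_x$, and sections $X',Y'$ of $C$ with the same values at $x$. Since $[X-X',Y-Y']$ vanishes at $x$, we have
\begin{equation}\label{frob}
[X',Y'](x)\equiv-[X,Y](x)\mod C_x .
\end{equation}

Suppose that a subalgebra lies strictly between $\hat\g$ and its isotropy subalgebra. Its values at $x$ form a subspace $0\ne C_x\ne V$ which is invariant under $\g_0$. By the orbit theorem, the orbit of $C_x$ in the Grassmann bundle has dimension $n$ and is locally a section. This section is a distribution $C$ near $x$ preserved by $\g$. By eq. \eqref{frob} its Frobenius tensor vanishes at $x$, hence near $x$ by transitivity. So $\g$ preserves a foliation near $x$. If $y\ne x$ lies in the plaque through $x$, then every $X\in\g$ vanishing at $x$ satisfies $X(y)\in C_y$. This contradicts Lemma \ref{basic} b). Thus the isotropy subalgebra is maximal.

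An operator with injective principal symbol on a compact manifold has a finite-dimensional kernel. If $\hat\g$ were finite-dimensional, then $D^k_\g$ would have injective symbol for large $k$. If $\hat\g$ consisted of holomorphic vector fields, then $\g_0$ would contain no map of real rank one, and $D^1_\g$ would have injective symbol. Both are impossible, so Cartan's theorem gives the first statement.

In type (K), $\g_0$ preserves exactly one hyperplane. These hyperplanes form an invariant distribution on $M$. By eq. \eqref{frob} its Frobenius tensor at $x$ agrees with that of the formal contact structure, so it is non-degenerate.
\end{proof}

\subsection{The invariant form}

\begin{prop}\label{form}
Let $G$ be transitive and $\hat\g$ of type \emph{(S)} or \emph{(H)}. Then $\g\subset\fc(\Theta)$ for a classical form $\Theta$, of degree $n$ or $2$ respectively.
\end{prop}

\begin{proof}
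In type (S) let $\Lambda:=\wedge^nTM$. In type (H), the 2-forms invariant under $[\g_0,\g_0]=\fsp(V)$ form a line at each point, and we let $\Lambda$ be the dual of this line bundle. In both cases $\overline G$ acts on $\Lambda$ and preserves the tautological $\Lambda$-valued form $\Theta$. For $X\in\g$ denote by $\delta_X$ the induced derivative on sections of $\Lambda$. In a local frame $e$ we write $\delta_Xe=c_Xe$. The connection given by $\nabla e=a\otimes e$ is invariant under $X$ if and only if $\cL_Xa=dc_X$. We construct an invariant flat connection.

If $\g_0$ is $\fsl(V)$ or $\fsp(V)$, then $c_X(x)=0$ whenever $X(x)=0$. Hence $\nabla_X:=\delta_X$ defines an invariant connection. It is flat because $[\delta_X,\delta_Y]=\delta_{[X,Y]}$.

Otherwise $\g_0$ contains the identity. We claim that $dc_X(x)=0$ if $X\in\g$ has vanishing 1-jet at $x$. In type (S), $-c_X$ is the divergence of $X$ with respect to a local volume form. Its differential at $x$ does not depend on that form, and it vanishes for the formal volume form in the definition of (S). In type (H) write $\Theta=\sigma\otimes e$, so that $\cL_X\sigma=-c_X\sigma$. Applying $d$ and evaluating at $x$ gives $dc_X\wedge\sigma=0$. As $n\ge 4$, the claim follows.

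The elements of $\g$ vanishing at $x$ act on the affine space of values at $x$ of connections, by the affine vector fields $a\mapsto a\circ DX(x)-dc_X(x)$. By the claim this action factors through $\g_0$. The identity is central in $\g_0$ and has a unique zero, which is therefore a zero for all of $\g_0$. Doing this at every point we obtain an invariant connection. Its curvature is a 2-form invariant under the identity of $\g_0$, hence it vanishes.

In a parallel frame, invariance says that $dc_X=0$. So $\cL_X\Theta=-c_X\Theta$ with $c_X$ constant. Finally, in type (H) the 3-form $d\Theta$ is invariant under $\fsp(V)$ at each point, so it is zero.
\end{proof}

\section{Invariant spaces of vector fields}\label{inv}

In this section we show that a closed invariant space of vector fields is determined, up to finite dimension, by a principal symbol. We assume throughout that $\cV$ is 2-transitive and that $\hat\g$ is of type (W), (S) or (H). Then $\g_0$ contains $\fsl(V)$ or $\fsp(V)$. Hence the lifts of $\g$ span the tangent spaces of $TM$ and of $T^*M$ away from the zero sections.

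Fix a Riemannian metric, and let $\cH$ be the Hilbert space of $L^2$ sections of $TM\otimes\CC$. We denote by $\Psi^m$ the pseudodifferential operators with symbols in H\"ormander's class $S^m=S^m_{1,0}$. No expansion in homogeneous terms is assumed. We use the following facts \cite[\S 18.1]{Hor}. The principal symbol, an element of $S^m/S^{m-1}$, is compatible with products, adjoints and diffeomorphisms. An operator in $\Psi^0$ is bounded on $\cH$, and it is compact if its principal symbol tends to zero as $|\xi|\to\infty$.

\begin{prop}\label{comm}
Let $T$ be a bounded operator on $\cH$. Suppose that all iterated commutators
$$[\cL_{X_1},[\cL_{X_2},\dots[\cL_{X_k},T]\dots]],\qquad X_1,\dots,X_k\in\g,$$
which a priori map smooth sections to distributions, are bounded on $\cH$. Then $T\in\Psi^0$.
\end{prop}

For $\g=\fX(M)$ this is the commutator criterion of Beals \cite{Beals} and Coifman--Meyer \cite{CM}. The point here is that $\g$ need not be stable under multiplication by functions. The proof is given in Appendix \ref{app}.

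\begin{thm}\label{proj}
Let $E\subset\fX(M)$ be a closed $G$-invariant subspace, and let $P$ be the orthogonal projection of $\cH$ onto the closure of $E\otimes\CC$.
\begin{itemize}
\item[a)] $P\in\Psi^0$, and $P$ maps $\fX(M)\otimes\CC$ onto $E\otimes\CC$.
\item[b)] Let $\pi$ be a principal symbol of $P$. As $\lambda\to\infty$, $\pi(x,\lambda\xi)$ converges, uniformly for $|\xi|=1$, to the orthogonal projection onto the complexification of a subspace $W_\xi(E)\subset T_xM$. This subspace is given for all $(x,\xi)$ by the same one of the expressions
$$0,\qquad \ker\xi,\qquad T_xM,\qquad\text{or, in type \emph{(H)} only,}\quad\{v:\xi\wedge\iota_v\Theta=0\}.$$
\end{itemize}
\end{thm}

\begin{proof}
a) Let $X\in\g$ and let $U_t$ be the pullback of vector fields by its flow. The $U_t$ form a strongly continuous group on $\cH$, and $(1-P)U_tP=0$ by Lemma \ref{basic} a). The operator $m_t:=U_t^*U_t$ is a smooth bundle endomorphism, depending smoothly on $t$, with $m_0=1$. Since $U_t^*=m_tU_{-t}$, we have
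$$(1-P)U_t^*P=(1-P)(m_t-1)U_{-t}P .$$
Taking adjoints we obtain
$$U_tP-PU_t=-PU_t(1-P)=-PU_{-t}^*(m_t-1)(1-P).$$
Hence $t\mapsto U_tPU_{-t}$ is strongly differentiable at $0$, with derivative
\begin{equation}\label{riccati}
[\cL_X,P]=-P\,\dot m_0\,(1-P).
\end{equation}
Consider the algebra generated by $P$ and the smooth bundle endomorphisms. By eq. \eqref{riccati} and the product rule, for every $T$ in this algebra $t\mapsto U_tTU_{-t}$ is strongly differentiable at $0$, and the derivative $[\cL_X,T]$ lies again in the algebra. So all iterated commutators of $P$ are bounded, and $P\in\Psi^0$ by Prop. \ref{comm}.

It remains to show that a smooth section $u$ in the range of $P$ lies in $E\otimes\CC$. Choose $X_1,\dots,X_N\in\g$ spanning $TM$, put $g_t:=e^{t_1X_1}\cdots e^{t_NX_N}$, and define
$$A_\epsilon u:=\int_{\RR^N}\rho_\epsilon(t)\,g_t^*u\,dt,$$
where $\rho_\epsilon$ is a mollifier. For each $x$ the map $t\mapsto g_t(x)$ is a submersion near $0$. So for small $\epsilon$ the operator $A_\epsilon$ has a smooth kernel, and it is continuous from $\cH$ to $\fX(M)\otimes\CC$. It preserves $E\otimes\CC$, hence it maps the range of $P$ into $E\otimes\CC$. For smooth $u$ we have $A_\epsilon u\to u$ in the $C^\infty$ topology.

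b) The functions $\pi(x,\lambda\xi)$, $\lambda\ge1$, form a relatively compact curve in the space of smooth endomorphism-valued functions on $T^*M\setminus0$. Its set of limit points as $\lambda\to\infty$ is therefore non-empty and connected. Let $q$ be a limit point. Since $P^2=P=P^*$, it is a field of orthogonal projections. For $g\in\overline G$ we have $(1-P)g_*Pg_*^{-1}=0$, so the range of $q$ is a $\overline G$-invariant subbundle over $T^*M\setminus0$. As $G$ is transitive on $T^*M\setminus0$, this subbundle is determined by one fiber $W\subset V\otimes\CC$, over some $\xi\in V^*$. The fiber is invariant under all $A\in\g_0$ with $\xi\circ A=0$.

Suppose that $W$ contains a vector $w\ne0$. If $\g_0\supset\fsl(V)$, we may take $A=v\otimes\eta$ with $\xi(v)=\eta(v)=0$. Then $W$ contains every $v\in\ker\xi$ which is not proportional to $w$, hence $W\supset\ker\xi$. In type (H), let $\sigma$ be the symplectic form on $V$. We may take $A=v\otimes\iota_v\sigma$ with $\xi(v)=0$. Unless $\iota_w\sigma$ is proportional to $\xi$, we have $\sigma(v,w)\ne0$ for an open dense set of $v\in\ker\xi$, and again $W\supset\ker\xi$. So $W$ is one of the subspaces listed. The set of limit points is thus finite and connected, that is, a single point.
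\end{proof}

\begin{remark}
For a unitary representation $P$ would commute with $G$, and one could study its kernel as an invariant distribution on $M\times M$. This is a classical way to prove irreducibility, see for instance \cite{VGG}. The action on vector fields is not unitary, and eq. \eqref{riccati} replaces the commutation relation.
\end{remark}

\begin{cor}\label{symb}
Let $E\subset E'$ be closed $G$-invariant subspaces of $\fX(M)$.
\begin{itemize}
\item[a)] $W(E)\subset W(E')$, with equality if and only if $E$ has finite codimension in $E'$. In that case $E'$ is the direct sum of $E$ and its orthogonal in $E'$. In particular $W(E)=0$ if and only if $E$ is finite-dimensional.
\item[b)] If a differential operator annihilates $E$, then its principal symbol at $\xi$ annihilates $W_\xi(E)$. In particular $W_\xi(E)\otimes\xi\subset E_0$.
\end{itemize}
\end{cor}

\begin{proof}
a) Let $P,P'$ be the two projections. The inclusion follows from $P'P=P$. The operator $P'-P\in\Psi^0$ is an orthogonal projection, and by Thm. \ref{proj} a) it maps the smooth sections onto a complement of $E\otimes\CC$ in $E'\otimes\CC$. If $W(E)=W(E')$, then $P'-P$ is compact, hence of finite rank. Conversely, if the codimension is finite, then $P'-P$ projects onto a finite-dimensional space of smooth sections. So it has a smooth kernel, and its principal symbol vanishes.

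b) If $D$ annihilates $E$ then $DP=0$. Take principal symbols and let $|\xi|\to\infty$. For the last statement use the operator $D^1_E$ of eq. \eqref{Dk}.
\end{proof}

In type (W) the principal symbol alone does not rule out $W_\xi(\g)=\ker\xi$. We have to look at the next order.

\begin{lemma}\label{typeW}
If $\hat\g$ is of type \emph{(W)}, then $W_\xi(\g)=T_xM$.
\end{lemma}

\begin{proof}
Otherwise $W_\xi(\g)=\ker\xi$, since $\g$ is infinite-dimensional. Let $P$ and $\pi$ be as in Thm. \ref{proj} for $E=\g$. We work in a chart, for $|\xi|$ large. There $\cL_X=X^i\partial_i-DX$, and $[\cL_X,P]$ has principal symbol $\hat X\pi-[DX,\pi]$, where
$$\hat X=X^i\partial_{x_i}-\xi_j(\partial_iX^j)\,\partial_{\xi_i}.$$
From $(1-P)[\cL_X,P]=0$ we get
\begin{equation}\label{sub}
(1-\pi)(\hat X\pi-DX\,\pi)\in S^{-1}\qquad\text{for all }X\in\g.
\end{equation}
The left hand side is linear in the 1-jet of $X$, and the 1-jets of finitely many elements of $\g$ span $J^1TM$. Put $w:=\xi/|\xi|^2$, so that $\xi(w)=1$. We combine the relations \eqref{sub}, with coefficients homogeneous of degree zero in $\xi$, so as to obtain the 1-jet with value $0$ and linear part $A=w\otimes\xi-\mathrm{Id}$. Since $\xi\circ A=0$, the term $\hat X\pi$ drops out. Since $(1-\pi)\pi\in S^{-1}$, we are left with
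$$\big((1-\pi)w\big)\otimes(\xi\circ\pi)\in S^{-1}.$$
Applying $\xi$ gives $(1-\xi(\pi w))\,(\xi\circ\pi)\in S^0$. The first factor lies in $S^0$ and tends to $1$, so $\xi\circ\pi\in S^0$. Hence $B:=\dv\circ P$ lies in $\Psi^0$, where $\dv$ is the Riemannian divergence. Let $b$ be its principal symbol.

For $X\in\g$ put $\theta:=d(\dv X)$. The identities $\dv[X,Y]=X(\dv Y)-\theta(Y)$ and $P\cL_XP=\cL_XP$ give
$$(X\circ B-B\circ\cL_X)\,P=\theta\circ P .$$
The operator in parentheses lies in $\Psi^0$ and has principal symbol $\hat Xb+b\,DX$. Suppose that the 1-jet of $X$ vanishes at $x$. Then this symbol vanishes over $x$, so $\theta_x\circ\pi(x,\xi)\to0$ as $|\xi|\to\infty$. Thus $\theta_x$ vanishes on $\ker\xi$ for every $\xi\neq 0$, that is, $\theta_x=0$. But in type (W) the 2-jet of $X$ is arbitrary, a contradiction.
\end{proof}

\section{The proof of Theorem \ref{main}}\label{proof}

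In this section we first show that $\g$ has finite codimension in the expected Lie algebra, and then that it misses no Hamiltonian vector field.

\begin{proof}[Proof of Thm. \ref{main}]
By Prop. \ref{formal} we may assume that $\hat\g$ is of type (W), (S) or (H), so that \S\ref{inv} applies. We treat the three types together, with the following notation.
\begin{itemize}
\item In type (W) put $\fs:=\fX(M)$ and $F:=TM$. For $\alpha\in\Gamma(F)$ put $X_\alpha:=\alpha$.
\item In types (S) and (H), take $\Theta$ as in Prop. \ref{form}. Put $\fs:=\fs(\Theta)$ and $F:=\wedge^{p-1}T^*M\otimes\Lambda$, where $p+1$ is the degree of $\Theta$.
\end{itemize}
In each case $\fs$ is closed and $G$-invariant, and $[X,X_\alpha]=X_{\cL_X\alpha}$ for $X\in\fs$. The Lie algebra $\g':=\g\cap\fs$ is closed and $G$-invariant, and has codimension at most one in $\g$. We have to show that $X_\alpha\in\g'$ for all $\alpha\in\Gamma(F)$. The statements about groups then follow from Lemma \ref{basic} a).

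\emph{The codimension of $\g'$ in $\fs$ is finite.} By Cor. \ref{symb} a) it suffices to show that $W(\g')=W(\fs)$. In type (W) this is Lemma \ref{typeW}. In the other types $\fs$ is annihilated by $Y\mapsto d\iota_Y\Theta$. So Cor. \ref{symb} gives
$$0\ne W_\xi(\g')\subset W_\xi(\fs)\subset\{v:\xi\wedge\iota_v\Theta=0\}.$$
The last space is the smallest non-zero subspace in the list of Thm. \ref{proj} b), so all three agree.

\emph{A large subalgebra acts trivially on $\fs/\g'$.} Let
$$\fk:=\{X\in\g':[X,\fs]\subset\g'\}.$$
This is the kernel of a finite-dimensional representation of $\g'$. It is closed, $G$-invariant and of finite codimension in $\g'$, hence $W(\fk)=W(\fs)$. By Cor. \ref{symb} b), $\fk_0$ contains $v\otimes\xi$ for all $\xi\neq 0$ and all $v\in W_\xi(\fs)$. Therefore $\fk_0\supset\fsl(V)$ in types (W) and (S), and $\fk_0\supset\fsp(V)$ in type (H). Further, the values of $\fk$ at $x$ form a non-zero $\g_0$-invariant subspace, so they span $V$.

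\emph{Conclusion.} Let $Z\in\fs$ be orthogonal to $\g'$. By Cor. \ref{symb} a) it is enough to show that $Z$ is orthogonal to every $X_\alpha$. Integrating by parts we write
$$\langle X_\alpha,Z\rangle=\int_M\gamma(\alpha),$$
where $\gamma$ is a smooth section of $F^*\otimes|{\wedge^nT^*M}|$. For $X\in\fk$ we have $X_{\cL_X\alpha}=[X,X_\alpha]\in\g'$. So $\int_M\gamma(\cL_X\alpha)=0$ for all $\alpha$, that is, $\cL_X\gamma=0$. In particular the value of $\gamma$ at any point is invariant under $\fk_0$.

In type (W), and in type (S) with $n\ge3$, this value lies in a representation of $\fsl(V)$ isomorphic to $V^*$ or to $\wedge^{n-2}V$. Neither has non-zero invariants, so $\gamma=0$.

In the remaining cases $\Theta$ has degree $2$ and $F=\Lambda$. The form $\Theta^{n/2}$ identifies the densities with $|\Lambda|^{-n/2}$. So $\gamma$ is a section of the flat line bundle $\Lambda^{-1}\otimes|\Lambda|^{-n/2}$. It is parallel, because $\fk$ preserves $\Theta$ and spans $TM$. If $\gamma\ne0$, then $\Lambda$ has trivial holonomy, hence a parallel section $\alpha\ne0$. Then $X_\alpha=0$, whereas $\gamma(\alpha)$ is a nowhere vanishing density and has non-zero integral. This contradiction shows that $\gamma=0$.
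\end{proof}

\begin{cor}\label{diff}
The Lie algebra of $\cV$ is $\fX(M)$ if and only if $\cV$ is 2-transitive and $\g$ realizes all 2-jets of vector fields at one point.
\end{cor}

\begin{proof}
The conditions are necessary by Lemma \ref{basic} b). For $n\ge2$ the vector fields of degree at most two generate all polynomial vector fields. So the second condition implies that $\hat\g$ is of type (W), and this leaves only case c) of Thm. \ref{main}.
\end{proof}

\section{Applications to observables}\label{obs}

In this section we answer the two questions of the introduction. Both answers rest on the following consequence of Thm. \ref{main}.

\begin{lemma}\label{invform}
Let $\cV$ be a 2-transitive set of vector fields preserving a differential form $\omega\ne0$ of positive degree. Then case d) of Thm. \ref{main} holds, and $\omega=s\,\Theta^k$ for some $k\ge1$ and some non-zero parallel section $s$ of $\Lambda^{-k}$.
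\end{lemma}

\begin{proof}
The form $\omega$ is preserved by $\g$, and it vanishes nowhere by transitivity. In cases a), b) and c), $\g_0$ contains an element with positive eigenvalues; for a) see Remark \ref{Tits}. Such an element annihilates no non-zero form of positive degree. So d) holds.

The linear isotropy of $\fh(\Theta)$ is $\fsl(V)$ or $\fsp(V)$, and the forms of positive degree invariant under it are the multiples of the powers of $\Theta_x$. Hence $\omega=s\,\Theta^k$ for a section $s$. It is parallel because $\fh(\Theta)$ preserves $\omega$ and $\Theta$ and spans $TM$.
\end{proof}

\subsection{Structures with enough observables}

\begin{thm}\label{enough}
Let $p\ge1$ and let $L\subset E^p$ be an involutive isotropic subbundle. The Hamiltonian vector fields of $L$ are 2-transitive if and only if $L$ is the graph of a form $\omega$ such that
\begin{itemize}
\item $\omega=0$, or
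\item $\omega$ is a volume form, or
\item near every point $\omega=\pm\sigma^k$ for a symplectic form $\sigma$.
\end{itemize}
\end{thm}

\begin{proof}
The Dorfman bracket with $X_\alpha+d\alpha$ is the Lie derivative along $X_\alpha$. So the Hamiltonian flows preserve $L$, and hence they preserve the linear space $\cV$ of Hamiltonian vector fields. Suppose that $\cV$ is 2-transitive. Then its values span $TM$, so $L$ projects onto $TM$. By isotropy, an element of $L\cap\wedge^pT^*M$ has zero contraction with every vector, and therefore vanishes. Thus $L$ is the graph of a closed form $\omega$, which is preserved by $\cV$. If $\omega\ne0$ we apply Lemma \ref{invform}, and we normalize a local parallel frame of $\Lambda$ so that $s=\pm1$.

Conversely, in each of the three cases every tangent vector is the value of a Hamiltonian vector field with arbitrarily small support. In the third case one uses the observables $f\sigma^{k-1}$, for $f$ a function with small support. So $\cV$ is 2-transitive by Lemma \ref{basic} b).
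\end{proof}

In particular, a compact multisymplectic manifold with enough observables has coordinates in which $\omega$ has constant coefficients.

\begin{ex}\label{C3}
Compactness cannot be dropped. The 3-form $\mathrm{Re}(dz_1\wedge dz_2\wedge dz_3)$ on $\CC^3$ is not in the above list. However the complex affine maps of determinant one are Hamiltonian for it, and they act 2-transitively.
\end{ex}

\subsection{Generating sets of observables}

Let $\omega$ be a symplectic form or a volume form, of degree $p+1$. Then all $(p-1)$-forms are observables. Given $\cA\subset\Omega^{p-1}(M)$, let $G$ be the group generated by its Hamiltonian flows. We say that $\cA$ is \emph{complete} if the forms $g_*\alpha$, for $g\in G$ and $\alpha\in\cA$, together with the closed forms, span a dense subspace of $\Omega^{p-1}(M)$.

\begin{thm}\label{SW}
\begin{itemize}
\item[a)] If $\omega$ is symplectic, then $\cA$ is complete if and only if $G$ acts 2-transitively.
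\item[b)] If $\omega$ is a volume form and $n\ge3$, then $\cA$ is complete if and only if $G$ acts 2-transitively and preserves no symplectic form defined up to sign.
\end{itemize}
If $\cA$ is complete, then $G$ is dense in $\Ham(M,\omega)$. If in addition $M$, $\omega$ and $\cA$ are real analytic, then the elements of $\cA$, their iterated brackets and the closed forms span a dense subspace of $\Omega^{p-1}(M)$.
\end{thm}

\begin{proof}
Let $\g\subset\fh(\omega)$ be the Lie algebra of $\{X_\alpha:\alpha\in\cA\}$. By the open mapping theorem, $\alpha\mapsto X_\alpha$ identifies the quotient of $\Omega^{p-1}(M)$ by the closed forms with $\fh(\omega)$, as Fr\'echet spaces. So $\cA$ is complete if and only if $\g=\fh(\omega)$. The conditions in a) and b) are then necessary, by Lemma \ref{basic} b) and because $\fsl(V)$ preserves no 2-form for $n\ge3$. The last two statements follow from Lemma \ref{basic} a) and c).

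Suppose that $G$ acts 2-transitively. By Lemma \ref{invform} we have $\fh(\Theta)\subset\g\subset\fc(\Theta)$ and $\omega=s\,\Theta^k$. If $k=1$, then $\fh(\Theta)=\fh(\omega)$ and $\cA$ is complete. If $k>1$, then $\omega$ is a volume form and $\Theta$ has degree $2$. The parallel section $s$ reduces the holonomy of $\Lambda$ to $\pm1$. Since $\g$ preserves $\Theta^k$, it preserves $\Theta$, which is a symplectic form defined up to sign.
\end{proof}

\begin{thm}\label{generic}
Let $\omega$ be a symplectic form or a volume form. The complete pairs of observables form a residual subset of $\Omega^{p-1}(M)\times\Omega^{p-1}(M)$. Similarly, for a residual set of pairs of vector fields on $M$, the two flows generate a dense subgroup of $\Diff_0(M)$.
\end{thm}

\begin{proof}
We use a transversality argument of the kind introduced by Lobry \cite{Lobry}, see also \cite{AS}. Let $F=\wedge^{p-1}T^*M$ in the first case, and $F=TM$ with $X_\alpha=\alpha$ in the second. Consider pairs $\alpha,\beta\in\Gamma(F)$. For a residual set of pairs, $X_\alpha$ and $X_\beta$ have no common zero. Then for any two points there is $t\in\{0,1,2\}$ such that $Z:=X_{\alpha+t\beta}$ vanishes at neither.

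Fix $t$ and integers $r,N$. Near a point $x$ with $Z(x)\ne0$, choose coordinates with $Z=\partial_1$, so that $\cL_Z$ acts as $\partial_1$ on the components of $\beta$. The $r$-jets at $x$ of the sections
\begin{equation}\label{iter}
\cL_Z^{m(r+1)}\beta,\qquad m=0,\dots,N-1,
\end{equation}
consist of pairwise distinct Taylor coefficients of $\beta$. So they can be prescribed arbitrarily while $\alpha+t\beta$ is kept fixed.

Now consider the manifold of jets of $(\alpha,\beta)$ of large order at two distinct points $x,y$, and its open subset on which $Z(x)$ and $Z(y)$ are non-zero. By the above, the $r$-jets of the sections \eqref{iter} define a submersion from this subset to the bundle of $N$-tuples in $J^r_xF\oplus J^r_yF$. The $N$-tuples which do not span form a finite union of submanifolds, of codimension greater than $2n$ if $N$ is large. By the multijet transversality theorem \cite[Thm. II.4.13]{GG}, a residual set of pairs avoids them. We intersect these residual sets over all $t$ and $r$.

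The vector field attached to $\cL_Z^k\beta$ is $\mathrm{ad}_Z^kX_\beta$. Hence, for a residual set of pairs, the Lie algebra of $\{X_\alpha,X_\beta\}$ has the same jets at any two points as $\fh(\omega)$, respectively $\fX(M)$. So the pair is 2-transitive, and if $\omega$ is a volume form then $\g_0=\fsl(V)$. We conclude by Thm. \ref{SW} and Cor. \ref{diff}.
\end{proof}

\section{Open questions}\label{open}

In this section we list three problems that the above arguments do not settle.

\begin{itemize}
\item[] In case b) of Thm. \ref{main}, does $\g$ contain all contact vector fields?
\end{itemize}
The proof of Prop. \ref{comm} breaks down there, because contact vector fields are not transitive on non-zero tangent vectors.

\begin{itemize}
\item[] Do the iterated brackets of a complete set of smooth observables span, with the closed forms, a dense subspace?
\end{itemize}
By Thm. \ref{SW} they do in the analytic case. In the smooth case a closed subspace invariant under a Lie derivative need not be invariant under the flow, and we used the flows in deriving eq. \eqref{riccati}.

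\begin{itemize}
\item[] Which non-compact multisymplectic manifolds have enough observables?
\end{itemize}
By Ex. \ref{C3}, the list must at least include real parts of holomorphic forms.

\appendix

\section{The proof of Proposition \ref{comm}}\label{app}

In this appendix we keep the assumptions of \S\ref{inv}. Let $\cT$ be the linear space of operators satisfying the hypothesis of Prop. \ref{comm}. It contains $\Psi^0$, because $\cL_X$ has a scalar principal symbol. It is stable under composition on either side with smooth bundle endomorphisms, and under commutators with $\cL_X$ for $X\in\g$. We first estimate the Schwartz kernels of its elements.

\begin{lemma}\label{kernel}
The kernel $K$ of an operator $T\in\cT$ is smooth off the diagonal. In a chart it satisfies, locally uniformly in $x$ and for small $h\ne0$,
$$|\partial_x^a\partial_h^b\,K(x,x+h)|\le C_{a,b}\,|h|^{-n-|b|}.$$
\end{lemma}

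\begin{proof}
First let $T$ be any bounded operator, and let $O$ be a chart. For small $r>0$ define a distribution by $k_r(x,\eta):=r^nK(x,x+r\eta)$. Let $\phi(x,\eta)$ be a test function supported in a fixed compact subset of $O\times\RR^n$, and write $\phi(x,\eta)=\int\hat\phi(x,\zeta)e^{i\zeta\eta}d\zeta$. For a fixed cutoff function $\chi$ and all small $r$ we have
$$\phi\Big(x,\frac{y-x}r\Big)=\int\hat\phi(x,\zeta)e^{-i\zeta x/r}\cdot\chi(y)e^{i\zeta y/r}\,d\zeta .$$
The integrand is the product of a function of $x$ and a function of $y$. Hence
\begin{equation}\label{unif}
|\langle k_r,\phi\rangle|\le C\|T\|\int\|\hat\phi(\cdot,\zeta)\|_{L^2}\,d\zeta\le C'\|T\|\,\|\phi\|_{H^n},
\end{equation}
with constants independent of $r$. The same expansion without rescaling shows that $K\in H^{-n}_{loc}(M\times M)$.

Now let $T\in\cT$. For $X\in\g$ let $X^{(2)}$ be the vector field $(X(x),X(y))$ on $M\times M$. In a product of charts, the kernel of $[\cL_X,T]$ differs from $X^{(2)}K$ by a term $a(x)K+Kb(y)$, where $a$ and $b$ are smooth matrices. By induction, each derivative $X_1^{(2)}\cdots X_k^{(2)}K$ is locally the kernel of a bounded operator.

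Off the diagonal the vector fields $X^{(2)}$ span the tangent spaces, by Lemma \ref{basic} b). So there all derivatives of $K$ lie in $H^{-n}_{loc}$, and $K$ is smooth.

Near the diagonal we use the coordinates $(x,\eta)$, in which
$$X^{(2)}=X(x)\cdot\partial_x+\frac{X(x+r\eta)-X(x)}r\cdot\partial_\eta .$$
The coefficients are smooth in $(x,\eta,r)$ up to $r=0$, where we obtain the lift of $X$ to $TM$. These lifts span the tangent spaces for $\eta\ne0$. Hence, for $x$ in a compact set, $\frac12\le|\eta|\le2$ and $r$ small, every derivative $\partial_x^a\partial_\eta^b$ is a combination of products of finitely many $X^{(2)}$, with coefficients bounded in $C^\infty$ uniformly in $r$. By eq. \eqref{unif}, all derivatives of $k_r$ are bounded in $H^{-n}_{loc}$ on this region, uniformly in $r$. By the Sobolev embedding theorem they are uniformly bounded for $|\eta|=1$. Taking $r=|h|$ gives the estimate.
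\end{proof}

\begin{lemma}\label{order}
If $T\in\cT$ and $f\in C^\infty(M)$, then $[f,T]\in\Psi^{-1}$.
\end{lemma}

\begin{proof}
The kernel of $[f,T]$ is $(f(x)-f(y))K$. By Lemma \ref{kernel}, off the diagonal it is a smooth function, which in a chart and with $h=y-x$ satisfies
\begin{equation}\label{gain}
|\partial_x^a\partial_h^b\,\kappa(x,h)|\le C_{a,b}\,|h|^{1-n-|b|},\qquad \kappa(x,h):=(f(x)-f(x+h))K(x,x+h).
\end{equation}
In particular $\kappa$ is locally integrable.

There is no further term supported on the diagonal. Indeed, let $\phi(x,y)$ be a test function, and let $\psi$ be a cutoff function equal to $1$ near $0$. The value of the kernel on $\phi\cdot\psi(h/r)$ is $\langle k_r,\Phi_r\rangle$, where
$$\Phi_r(x,\eta)=(f(x)-f(x+r\eta))\,\phi(x,x+r\eta)\,\psi(\eta).$$
All derivatives of $\Phi_r$ are $O(r)$, so this value tends to zero with $r$ by eq. \eqref{unif}.

The symbol of $[f,T]$, cut off to the chart, is therefore the Fourier transform in $h$ of a compactly supported function satisfying \eqref{gain}. We decompose this function into dyadic pieces supported where $|h|\sim2^{-j}$, and integrate by parts. For every $N$, the derivative $\partial_x^a\partial_\xi^c$ of the symbol is bounded by a constant times
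$$\sum_{j\ge0}2^{-j(1+|c|)}\,(1+2^{-j}|\xi|)^{-N}.$$
For $N>1+|c|$ this sum is $O((1+|\xi|)^{-1-|c|})$.
\end{proof}

\begin{proof}[Proof of Prop. \ref{comm}]
Let $T\in\cT$, $f\in C^\infty(M)$ and $X\in\g$. By Lemma \ref{order},
$$[f\cL_X,T]=f[\cL_X,T]+[f,T]\cL_X\in\cT+\Psi^0\subset\cT .$$
Since $\g$ spans $TM$, every first order operator with scalar principal symbol is a sum of operators $f\cL_X$ and a bundle endomorphism. So $\cT$ is stable under commutators with all such operators.

Let $\chi$ be a cutoff function supported in a chart, put $T':=\chi T\chi\in\cT$, and define the matrix
$$a(x,\xi):=e^{-ix\xi}\,T'(e^{i(\cdot)\xi})(x).$$
This is the symbol of $T'$. Each of its derivatives in $x$ is the symbol of an iterated commutator of $T'$ with the $\partial_j$. These commutators are bounded, and their kernels are supported in a fixed compact set. Hence every $x$-derivative of $a(\cdot,\xi)$ is bounded in $L^2$ uniformly in $\xi$, and so it is uniformly bounded by the Sobolev embedding theorem. Further, $\partial_{\xi_j}a$ is the symbol of $i[T',x_j]$, which lies in $S^{-1}$ by Lemma \ref{order}. Together these facts say that $a\in S^0$. Since the kernel of $T$ is smooth off the diagonal, we conclude that $T\in\Psi^0$.
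\end{proof}

\end{document}
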